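# Rigidity of random-cluster interfaces beyond the planar critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gielis and Grimmett proved that the Dobrushin interface of the random-cluster model on $\mathbb Z^3$ is rigid when $q\ge1$ and $p$ is sufficiently close to $1$. We prove rigidity, with exponential tails for the displacement, for all $p$ above an explicit threshold. This threshold lies strictly below the critical point of the planar model with cluster weight $\max(q,2)$. The main tool is a strict form of van Beijeren's inequality, valid for every real $q\ge1$. We also show that in dimensions $d\ge4$ every Potts model has non-translation-invariant Gibbs states at all temperatures below the critical one.

## 1. Introduction

### Setting

Fix $d\ge3$, $q\ge1$ and $p\in(0,1)$. Put $v=p/(1-p)$ and $\pi=v/(v+q)\ge p/q$. Write points of $\mathbb Z^d$ as $(x,j)$, where $j\in\mathbb Z$ is the *height*. *Layer* $j$ is the copy of $\mathbb Z^{d-1}$ at height $j$.

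Let $\Lambda=[-L,L]^{d-1}\times[-M',M]$. Edges with no endpoint in $\Lambda$ are frozen: they are closed if they join height $0$ to height $1$, and open otherwise. Let $C^+$ and $C^-$ be the open clusters containing the upper and the lower exterior of $\Lambda$. Give a configuration the weight
$$v^{\#\text{open unfrozen edges}}\;q^{\#\text{finite clusters}}\;\mathbf 1\{C^+\ne C^-\}.$$
Letting $M,M'\to\infty$ gives the measure $\bar\phi_L$ of Gielis and Grimmett [GG]. It is invariant under $j\mapsto1-j$, which exchanges $C^+$ and $C^-$. Put
$$s_z=\mathbf 1\{z\in C^+\}-\mathbf 1\{z\in C^-\}.$$

For integer $q\ge2$, colour $C^+$ with $1$, colour $C^-$ with $2$, and colour the other clusters independently and uniformly. This gives the Potts model with Dobrushin boundary condition and $p=1-e^{-\beta}$. In it, $\mathbb P(\sigma_z=1)-\mathbb P(\sigma_z=2)=\bar\phi_L(s_z)$.

### Previous results

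Extending Dobrushin's theorem [D], Gielis and Grimmett [GG, Theorems 1–3] proved rigidity for $d=3$, $q\ge1$ and $p$ sufficiently close to $1$. Uniformly in $L$, the interface is flat at a given place with high probability, and $(x,0)$ is then joined to the lower boundary within its layer. The displacement of the interface has an exponential tail. They asked how far towards the critical point this remains true, and wrote that they were unable to extend van Beijeren's method.

For $q\ne2$, all later results that I know are perturbative. Černý and Kotecký [CK] treat the order–disorder interface for large $q$. Chen and Lubetzky [CL] determine the extrema of the interface for $p$ close to $1$.

For $q=2$ there are two non-perturbative results. Van Beijeren [vB] proved that the magnetisation next to the interface is at least the spontaneous magnetisation in dimension $d-1$. This gives non-translation-invariant states for $\beta>\beta_c(d-1)$. Jiang and Lang [JL] recently proved a positive lower bound for all $\beta>\beta_c(d)$ when $d\ge4$. Both proofs use inequalities special to the Ising model. For $d=3$, to my knowledge, van Beijeren's range has not been improved, and exponential tails are known only at sufficiently low temperature [D, GL].

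### New results

Define
$$\hat q=\max(q,2),\qquad \delta=\frac{p^3(1-p)^{4d-4}}{5q^4},\qquad \tilde q=\frac{\hat q}{1+\delta}\in(1,\hat q).$$
Let $\phi^1_{L,q'}$ be the wired random-cluster measure with parameters $(p,q')$ on the edges of $\mathbb Z^{d-1}$ that meet $[-L,L]^{d-1}$, all other edges being open. Let $\theta(p,q')$ be the percolation probability of the infinite-volume wired measure on $\mathbb Z^{d-1}$.

**Theorem 1.** Let $d\ge3$ and $q\ge1$. Put $q_j=\hat q$ for $j\in\{0,1\}$ and $q_j=\tilde q$ otherwise.

(a) For all $L$ and $j$, the law under $\bar\phi_L$ of the configuration in layer $j$ stochastically dominates $\phi^1_{L,q_j}$.

(b) For all $L$, $x$ and $j\le0$,
$$-\bar\phi_L(s_{(x,j)})\ \ge\ \bar\phi_L\big((x,j)\text{ is joined to the exterior within layer }j\big)\ \ge\ \theta(p,q_j).$$
For $j\ge1$ the same holds with $+\bar\phi_L(s_{(x,j)})$ on the left.

(c) If $\theta(p,\tilde q)>0$, then every weak limit point of $\bar\phi_L$ as $L\to\infty$ has at least two infinite clusters almost surely, and is not translation invariant.

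The critical point is strictly increasing in the cluster weight [G, Theorem 5.10]. So (c) applies for all $p$ above a threshold strictly smaller than $p_c(\mathbb Z^{d-1},\hat q)$.

Now let $d=3$. Let $U$ be the union of the clusters, other than $C^-$, that contain a vertex of height at least $1$. Let $\Sigma$ be the set of plaquettes dual to the edges with exactly one endpoint in $U$. These edges are closed, and $\Sigma$ separates $C^+$ from $C^-$. As in [GG], the displacement $D(x,\Sigma)$ is the supremum of $|h-\frac12|$ over the points $(x,h)$ lying on $\Sigma$.

The interface $\Delta$ of [GG] is defined differently. Call two plaquettes adjacent if they share a side. Among the plaquettes dual to closed edges, $\Delta$ is the component containing those dual to the frozen closed edges. It absorbs every dual cluster it touches, so it cannot be expected to stay flat once such clusters percolate in the bulk. This is why we use $\Sigma$.

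**Theorem 2.** Let $d=3$ and $q\ge1$, and assume
$$\Big(\frac p{1-p}\Big)^2\Big(1+\frac{p^3(1-p)^8}{5q^4}\Big)>\max(q,2).\tag{$*$}$$
There are $c,C>0$, depending only on $p$ and $q$, such that for all $L$, $x$ and $n\ge0$:

(a) $\bar\phi_L(s_{(x,1)})=-\bar\phi_L(s_{(x,0)})\ge c$;

(b) $\bar\phi_L\big((x,-n)\in C^+\big)=\bar\phi_L\big((x,n+1)\in C^-\big)\le Ce^{-cn}$;

(c) $\bar\phi_L\big(D(x,\Sigma)\ge n\big)\le Ce^{-cn}$;

(d) if $p>10q/(10q+1)$, then also $\bar\phi_L\big(D(x,\Delta)\ge n\big)\le Ce^{-cn}$.

Condition $(*)$ holds on an interval $(p_*(q),1)$ with
$$p_*(q)<\frac{\sqrt{\hat q}}{1+\sqrt{\hat q}}=p_c(\mathbb Z^2,\hat q).$$
So the percolation interface is rigid for all $p\ge2-\sqrt2$. Every three-dimensional Potts interface is rigid up to, at, and slightly above the planar critical temperature. For the Ising model, the roughening temperature is therefore strictly larger than van Beijeren's bound. This strict gain is numerically tiny, and we have not optimised it.

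**Theorem 3.** Let $d\ge4$, let $q\ge2$ be an integer, and let $1-e^{-\beta}>p_c(\mathbb Z^d,q)$. Then the $q$-state Potts model on $\mathbb Z^d$ has a Gibbs state that is not translation invariant.

This range is optimal apart from its endpoint. The case $q=2$, and the construction of the state, are due to Jiang and Lang. For $q\ge3$ we do not show that this state arises from the Dobrushin boundary condition. Nor do we decide whether a roughening transition occurs when $d=3$.

We use the standard properties of random-cluster measures in [G] freely. Constants $c,C$ may change from line to line, and never depend on $L$ or on position.

## 2. Preliminaries

**The cylinder limit.** The limit defining $\bar\phi_L$ exists however $M,M'\to\infty$, for every event depending on finitely many edges and finitely many $s_z$. The argument is that of [GG, Lemma 8], as follows.

The finite-volume measure is the wired measure conditioned on the event $\mathcal D$ that no open path of unfrozen edges joins the two exteriors. The wired measures converge by monotonicity, and they give $\mathcal D$ probability at least $(1-p)^{(2L+1)^{d-1}}$. With probability tending to $1$ as $R\to\infty$, uniformly in $M$ and $M'$, each of the height intervals $[R,2R]$ and $[-2R,-R]$ contains a completely open layer. In that case $\mathcal D$, and the $s_z$ at heights in $[-R,R]$, are determined by the edges at heights in $[-2R,2R]$.

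**Holley's criterion.** Write $\omega^e$ and $\omega_e$ for $\omega$ with $e$ opened and closed respectively. We use the following case of Holley's inequality.

> **(H)** Let $\mu$ be a probability measure on the edge configurations of a finite graph, and let $q'\ge1$. Suppose that $\mu(\omega^e)\ge(v/q')\mu(\omega_e)$ always, and that $\mu(\omega^e)\ge v\mu(\omega_e)$ when the ends of $e$ are joined in $\omega_e$. Then $\mu$ dominates the random-cluster measure with parameters $(p,q')$.

**Bulk measures.** For a cube $Q$, let $E(Q)$ and $\partial Q$ be the sets of edges with two endpoints and with exactly one endpoint in $Q$. A *bulk measure* on $Q$ is a $(p,q)$ random-cluster measure on $E(Q)$ with any boundary condition, conditioned on any fixed set of edges being open. The conditioning allows $Q$ to overlap the exterior of the cylinder.

Under a bulk measure, each edge is open with conditional probability at least $\pi$. The conditional law in a subcube, given all other edges, is again a bulk measure. Let $\Psi_Q(A)$ be the largest probability that a bulk measure on $Q$ gives to $A$.

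**Lemma 1.** Let $Q$ be a cube whose vertices have heights at most $-1$. Let $F\subset\partial Q$, and let the event $A$ depend only on $E(Q)$. Then
$$\bar\phi_L\big(A,\ \text{every open edge of }\partial Q\text{ in }C^+\text{ belongs to }F\big)\le(1-p)^{-|F|}\,\Psi_Q(A).$$

*Proof.* It suffices to work in finite volume. Frozen edges of $\partial Q$ lie in $C^-$, so we may remove them from $F$.

Close all edges of $F$. This preserves $A$ and $\mathcal D$, and produces a configuration with $C^+\cap Q=\emptyset$. Since $q\ge1$, the total weight of the preimages of a configuration is at most $(1+v)^{|F|}=(1-p)^{-|F|}$ times its own weight.

The event $\{C^+\cap Q=\emptyset\}$ is determined by the edges outside $E(Q)$. On this event $\mathcal D$ puts no constraint on $E(Q)$, so the conditional law in $Q$ is a bulk measure. ∎

**Lemma 2.** Let $P$ be a translation-invariant law on edge configurations of $\mathbb Z^d$. Suppose that, for arbitrarily large cubes $Q$, we have $P(A)\le(1-p)^{-|\partial Q|}\Psi_Q(A)$ for all $A$ depending on $E(Q)$. Then $P$-almost surely there is at most one infinite cluster.

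*Proof.* Let $e$ be an edge and $A$ a cylinder event not depending on $e$. Choose $k\ge c|Q|$ translates $(A_i,e_i)$ of $(A,e)$ with disjoint supports in $Q$, and put
$$Y=\frac1k\sum_i\mathbf 1_{A_i}\,(\omega(e_i)-\pi).$$
Under a bulk measure, given the other edges, the $\omega(e_i)$ dominate independent Bernoulli($\pi$) variables. Hoeffding's inequality gives $\Psi_Q(Y\le-t)\le e^{-2t^2k}$ for $t>0$.

Since $|\partial Q|=o(k)$, it follows that $P(Y\le-t)\to0$ as $Q$ grows. But $Y\ge-1$, and its $P$-mean is $P(A,\ e\text{ open})-\pi P(A)$. This mean is therefore nonnegative, so $P$ is insertion tolerant. The Burton–Keane theorem, in its form for stationary insertion-tolerant measures [BK, GKN], gives uniqueness. ∎

## 3. The reflection inequality

A *network* is a finite multigraph with edge weights $v_e>0$ and two terminal vertices, $+$ and $-$. A cluster is *free* if it contains neither terminal. Give a configuration the weight
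$$\mathbf 1\{+\not\leftrightarrow-\}\ q^{\#\text{free clusters}}\prod_{e\text{ open}}v_e .$$
Let $Z$ be the total weight, $P$ the normalised measure and $E$ its expectation. Put $s_u=\pm1$ if $u\leftrightarrow\pm$, and $s_u=0$ otherwise.

Van den Berg, Häggström and Kahn [BHK, Theorem 2.1] proved the following for $q\ge1$. Under $P$, any two functions of the terminal clusters that are increasing in the cluster of $+$ and decreasing in the cluster of $-$ are positively correlated. In particular,
$$\operatorname{Cov}\big(f(s_u),g(s_w)\big)\ge0\qquad\text{for increasing }f,g.\tag{1}$$

A *bridge* from $x$ to $y$ is a path $x,u,w,y$ or $x,u,y$ whose inner vertices are non-terminals of degree $2d$, incident only to edges of weight $v$. For $i,k\in\{+,-\}$, let $Z^{ik}$ be the partition function of the network in which $x$ is identified with $i$ and $y$ with $k$. Put
$$\varepsilon=p^3(1-p)^{4d-4}/q^2=5q^2\delta.$$

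**Lemma 3.** Let $x,y$ be distinct non-adjacent non-terminal vertices, without loops, that are joined by a bridge. Then
$$Z^{++}Z^{--}\ge(1+\varepsilon)^2Z^{+-}Z^{-+}.$$

*Proof.* Number the edges at $x$ and the edges at $y$. Delete $x$ and $y$. Reattach the first $l$ edges of $x$ and the first $m$ edges of $y$ to $+$, and their remaining edges to $-$. Call the resulting partition function $Z_{l,m}$. By telescoping,
$$\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}}=\prod_{l,m\ge1}\frac{Z_{l,m}Z_{l-1,m-1}}{Z_{l,m-1}Z_{l-1,m}}.\tag{2}$$

Fix one factor. Let the $l$-th edge of $x$ have other end $u$ and weight $\lambda$. Let the $m$-th edge of $y$ have other end $w$ and weight $\lambda'$. The four networks in this factor differ only in the terminals $i,k$ to which these two edges are attached. Write $Z(i,k)$ for their partition functions. Let $Z_0,P_0,E_0$ refer to the network without the two edges.

Put $f_i(s)=\mathbf 1\{s=i\}+q^{-1}\mathbf 1\{s=0\}$. Then $f_+$ is increasing and $f_-$ is decreasing. Opening the first edge multiplies the weight of a configuration by $\lambda f_i(s_u)$. Opening the second multiplies it by $\lambda'f_k(s_w)$. Opening both multiplies it by the product of these, unless $u$ and $w$ lie in the same free cluster. In that case the multiplier is $\lambda\lambda'\mathbf 1\{i=k\}/q$. If $\gamma$ is the $P_0$-probability of this exceptional case, then
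$$\frac{Z(i,k)}{Z_0}=E_0\big[(1+\lambda f_i(s_u))(1+\lambda'f_k(s_w))\big]+\lambda\lambda'\gamma\,\frac{q\mathbf 1\{i=k\}-1}{q^2}.$$

Set
$$a_i=E_0[1+\lambda f_i(s_u)],\qquad b_k=E_0[1+\lambda'f_k(s_w)],\qquad t=\frac{\gamma\lambda\lambda'}{q^2(1+\lambda)(1+\lambda')}<1.$$
Since $a_i\le1+\lambda$ and $b_k\le1+\lambda'$, inequality (1) gives
$$Z(i,i)\ge Z_0\,a_ib_i\,(1+(q-1)t),\qquad Z(i,-i)\le Z_0\,a_ib_{-i}\,(1-t).$$
The factor in (2) is therefore at least
$$\Big(\frac{1+(q-1)t}{1-t}\Big)^2\ge(1+qt)^2\ge1.$$

Now take the factor belonging to the first and last edges of the bridge, so that $qt=\gamma p^2/q$. An edge of weight $v$ is closed with conditional probability at least $1-p$. If $u\ne w$, close the at most $4d-4$ remaining edges at $u$ and $w$ other than $uw$. The edge $uw$ is then open with conditional probability $\pi\ge p/q$. If $u=w$, close the $2d-2$ remaining edges at $u$. In both cases $\gamma\ge(1-p)^{4d-4}p/q$, and so $qt\ge\varepsilon$. ∎

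**Lemma 4.** Suppose that a weight-preserving automorphism of a network exchanges the terminals and fixes $x$ and $y$. Then $E[s_xs_y]\ge0$. If a new edge $xy$ of weight $v$ is added, the odds that it is open are at least $v/\hat q$. If $x,y$ also satisfy the hypotheses of Lemma 3, these odds are at least $v/\tilde q$.

*Proof.* By symmetry $E s_x=0$, so (1) gives $E[s_xs_y]\ge0$.

In the network without the new edge, define
- $a=P(s_xs_y=1)$ and $b=P(s_xs_y=-1)$;
- $g=P(x,y\text{ lie in the same free cluster})$;
- $r_1=P(\text{exactly one of }s_x,s_y\text{ is }0)$;
- $r_2=P(x,y\text{ lie in distinct free clusters})$.

These five numbers sum to $1$, and we have shown $a\ge b$. Put $r=r_1+r_2$ and
$$X=a-b+g=1-2b-r\ge0.$$
The odds that the new edge is open equal
$$v\Big(a+g+\frac rq\Big)\ \ge\ \frac v{\hat q}\,(2a+2g+r)\ =\ \frac v{\hat q}\,(1+X).$$

It remains to show that $X\ge\delta$ under the hypotheses of Lemma 3. Directly from the definitions,
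$$\frac{Z^{++}+Z^{--}}Z=a+\frac{2g}q+\frac{r_1}q+\frac{2r_2}{q^2},\qquad \frac{Z^{+-}+Z^{-+}}Z=b+\frac{r_1}q+\frac{2r_2}{q^2}.$$
By symmetry $Z^{++}=Z^{--}$ and $Z^{+-}=Z^{-+}$, so Lemma 3 gives $Z^{++}\ge(1+\varepsilon)Z^{+-}$. Hence
$$2X\ \ge\ a-b+\frac{2g}q\ \ge\ \varepsilon\Big(b+\frac{r_1}q+\frac{2r_2}{q^2}\Big)\ \ge\ \frac{\varepsilon(1-X)}{2q^2}.$$
Thus $X\ge\varepsilon/(4q^2+\varepsilon)\ge\delta$. ∎

### Proof of Theorem 1

By symmetry we may assume $j\le0$. Take the box $[-L,L]^{d-1}\times[j-M,j+M]$ with $M>|j|$, and give weight $v$ to each edge meeting it. Identify the exterior endpoints of these edges as follows:
- those of height at least $1$ become the terminal $+$;
- those of height at most $2j-1$ become the terminal $-$;
- those of height in $[2j,0]$ become a single non-terminal vertex $W$.

Join $W$ to each terminal by an edge of weight $\lambda$, and call the resulting measure $P_\lambda$. Reflection in layer $j$ is an automorphism of this network. It exchanges the terminals, and it fixes $W$ and every vertex and edge of layer $j$.

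The two added edges cannot both be open. As $\lambda\to\infty$, each is open with probability tending to $\frac12$. Given that the edge from $W$ to $-$ is open, the lattice edges have exactly the Dobrushin measure of the box. Given that the other is open, they have its mirror image. These two measures have the same marginal on layer $j$. So the layer-$j$ marginal of $P_\lambda$ converges to that of $\bar\phi_L$, which we call $\mu$, as $\lambda\to\infty$ and then $M\to\infty$.

**(a)** Let $e=xy$ be an edge of layer $j$, and condition $P_\lambda$ on the other edges of that layer. This contracts the open ones and deletes the closed ones, which preserves the reflection symmetry.

If $x$ and $y$ have been identified, the odds that $e$ is open equal $v$. Otherwise apply Lemma 4 to the contracted network with $e$ removed. In it $x$ and $y$ are non-adjacent and carry no loops. If both ends of $e$ are in the box, the three-edge detour through layer $j+1$ is a bridge. If $y$ is exterior and $j\le-1$, then both $y$ and the vertex above it belong to $W$, so the detour is a bridge of length two.

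Passing to the limit, we obtain
$$\mu(\omega^e)\ge\mu(\omega_e)\cdot\begin{cases}v&\text{if the ends of $e$ are joined in $\omega_e$, with the exterior wired},\\ v/\tilde q&\text{if $j\le-1$, or if $e$ has no exterior endpoint},\\ v/\hat q&\text{always.}\end{cases}\tag{3}$$
Now (H) gives (a).

**(b)** Let $z$ be a vertex of layer $j$. Given the whole configuration of that layer, Lemma 4 shows that $s_zs_W$ has nonnegative conditional mean. Moreover $s_z=s_W$ if $z$ is joined to $W$ within the layer. Therefore
$$E_\lambda[s_zs_W]\ge P_\lambda(z\leftrightarrow W\text{ within layer }j,\ s_W\ne0).$$
In the limit the left side tends to $-\bar\phi_L(s_z)$, and $P_\lambda(s_W=0)\to0$. This proves the first inequality. The second follows from (a).

**(c)** Apply (a) to layers $-1$ and $2$. The infinite-volume wired measure with parameters $(p,\tilde q)$ percolates almost surely. So the cube $[-r,r]^d$ meets both $C^+$ and $C^-$ with probability tending to $1$ as $r\to\infty$, uniformly in $L$.

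The event that a given cube meets two distinct infinite clusters is closed in the product topology. Hence any weak limit point $P$ has at least two infinite clusters almost surely. By Lemma 1 with $F=\partial Q$, it satisfies the inequality in Lemma 2. So it cannot be translation invariant. ∎

## 4. Planes and blocks

In Sections 4 and 5 we take $d=3$ and assume $(*)$, that is, $v^2>\tilde q$. Distances and diameters are in the supremum norm $\|\cdot\|$.

By [BD], the planar model with parameters $(p,\tilde q)$ is supercritical and its dual is subcritical. By [DRT, Theorem 1.2], in a subcritical random-cluster model with cluster weight at least $1$, the centre of a box of radius $n$ is joined to its boundary with probability at most $Ce^{-cn}$, even under the wired boundary condition. We apply this to the dual model and call it *dual decay*.

**Lemma 5.** Consider the planar model with parameters $(p,\tilde q)$.

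(a) There is $\alpha>0$ such that, under the free measure on any square, any two vertices are joined with probability at least $\alpha$.

(b) For every $\eta>0$ there are $K_0,c,C$ such that the following holds for $K\ge K_0$ and $N\ge1$. Split $KN$ consecutive vertices of a lattice line into $N$ consecutive pieces of $K$ vertices. Under $\phi^1_{L,\tilde q}$, the probability that at least $\eta N$ pieces miss the infinite cluster is at most $Ce^{-cKN}$.

*Proof.* (a) By FKG it suffices to join an arbitrary vertex $x$ to a vertex $o$ nearest the centre. Take a shortest lattice path $e_1,\dots,e_m$ from $x$ to $o$ that stays within distance $1$ of the straight segment. The distance from $e_i$ to $x$, to $o$ and to the boundary is at least $c\min(i,m-i)-C$.

If $x\not\leftrightarrow o$, then some $e_i$ is crossed by a dual-open path that surrounds $x$, surrounds $o$, or reaches the boundary. By dual decay, there is a constant $i_0$ such that, with probability at least $\frac12$, this happens for no $i$ with $\min(i,m-i)>i_0$. That event is increasing. By FKG we may also require the at most $2i_0+1$ remaining edges to be open, at a bounded cost.

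(b) Let $n=KN$, and choose coordinates so that the vertices are $(1,0),\dots,(n,0)$. A piece that misses the infinite cluster is surrounded by a dual-open circuit. This circuit contains a dual vertex $y_i=(i+\frac12,\frac12)$ with $i\ge1$. If $i>2n$, the circuit has width at least $i-n$. By dual decay, such circuits have total probability at most $Ce^{-cn}$.

Reveal the dual clusters of $y_1,\dots,y_{2n}$ in turn. Let $D_i$ be the width of the cluster of $y_i$ if that cluster is new, and $0$ otherwise. A cluster of width $D$ surrounds at most $\lfloor D/K\rfloor$ pieces. So it suffices to bound the probability that
$$\sum_{i\le 2n}D_i\mathbf 1\{D_i\ge K\}\ge\eta n.$$

The dual measure is free. Given the clusters already revealed, the rest is a free measure on a subgraph. So each $D_i$ has a conditional tail bounded by $Ce^{-2c_0t}$, for some $c_0>0$. For large $K$, the conditional mean of $\exp(c_0D_i\mathbf 1\{D_i\ge K\})$ is then at most $e^{c_0\eta/4}$. Markov's inequality gives the bound $e^{-c_0\eta n/2}$. ∎

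Tile $\mathbb Z^3$ by cubes $B_a$, $a\in\mathbb Z^3$, of side $K$, called *blocks*. Put $\hat B_a=\bigcup_{\|a'-a\|\le2}B_{a'}$. Call $a$ *good* if the configuration in $\hat B_a$ has exactly one cluster of diameter at least $K$, and this cluster meets $B_a$. Otherwise call $a$ *bad*.

The next lemma is a coarse-graining estimate of the kind in [P]. We include the proof because some of our edges are frozen open.

**Lemma 6.** $\rho(K):=\Psi_{\hat B_a}(a\text{ is bad})\le Ce^{-cK}$.

*Proof.* Fix a bulk measure on $\hat B_a$ and a coordinate direction. Let $H_t$ be the square slice of $\hat B_a$ on which this coordinate equals $t$. Let $\mathcal F_t$ be generated by the edges having an endpoint where the coordinate is less than $t$.

We claim that, if $H_t$ is not the last slice, then given $\mathcal F_t$ the configuration in $H_t$ dominates the free planar measure with parameters $(p,\tilde q)$. Given also the other edges of $H_t$, an unconditioned edge $e$ of $H_t$ is open with odds $v(\kappa+(1-\kappa)/q)$. Here $\kappa$ is the conditional probability that its ends are joined, given that $e$ is closed. The detour through $H_{t+1}$ gives $\kappa\ge\pi^3\ge\delta$. So the odds are at least $v(1+\kappa)/\hat q\ge v/\tilde q$. They equal $v$ if the ends are joined in $H_t\setminus e$. The claim follows from (H).

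Suppose that two distinct clusters both meet $H_t$ and $H_{t+K}$. Pick $x,y\in H_t$, one in each. For $1\le k<K$, both $x$ and $y$ are joined to $H_{t+k}$ by edges of $\mathcal F_{t+k}$. Choose endpoints $x_k,y_k\in H_{t+k}$ of such connections, measurably with respect to $\mathcal F_{t+k}$. These endpoints are not joined within $H_{t+k}$.

By the claim and Lemma 5(a), each such failure has conditional probability at most $1-\alpha$. Sum over $x$, $y$, $t$ and the three directions. With probability at least $1-CK^5(1-\alpha)^{K-1}$, no two distinct clusters span a common coordinate interval of length $K$.

Next consider the $K$ slices orthogonal to the third direction that meet $B_a$. In each, given the earlier ones, a fixed vertex of $B_a$ is joined to two opposite corners of the slice with probability at least $\alpha^2$. So with probability at least $1-(1-\alpha^2)^K$, some cluster meets $B_a$ and spans $\hat B_a$ in directions $1$ and $2$. Likewise some cluster spans $\hat B_a$ in directions $1$ and $3$.

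When all these events occur, those two clusters coincide, and every cluster of diameter at least $K$ coincides with them. ∎

The cubes $\hat B_a$ with $a$ in one residue class modulo $5$ are disjoint. Hence, for any set $\Gamma$ of indices with $\hat B_a\subset Q$ for all $a\in\Gamma$,
$$\Psi_Q(\text{all }a\in\Gamma\text{ are bad})\le\rho(K)^{|\Gamma|/125}.\tag{4}$$

## 5. Proof of Theorem 2

Theorem 1 controls each layer separately, but gives no independence between layers. We get exponential decay by showing that $C^+$ is sparse deep below the plane, yet cannot reach a point without being dense near it.

Let $z=(x,-n)$ and $R=z+[-n/2,n/2]^3$. We may assume that $n$ is large.

**Lemma 7.** For every $\eta>0$ there are $c,C$ such that $\bar\phi_L(|C^+\cap R|\ge3\eta n^3)\le Ce^{-cn}$.

*Proof.* Choose $K\ge K_0(\eta)$ with $\rho(K)^{\eta/125}\le\frac14$. Cover $R$ by a cube of $N^3$ blocks, where $N=\lceil(n+1)/K\rceil$. Both $C^+$ and $C^-$ are infinite, so a block that meets both is bad.

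Apply Lemma 1 to the union $Q$ of the corresponding cubes $\hat B_a$, with $F=\partial Q$. By (4), the probability that at least $\eta N^3$ blocks are bad is at most $e^{Cn^2}2^{N^3}4^{-N^3}\le Ce^{-n}$.

Through each of the $N^2$ rows of blocks in the first coordinate direction, choose a lattice line. It lies in a layer $j\le-1$. By Theorem 1(a) and Lemma 5(b), with probability at least $1-CN^2e^{-cn}$, every row has fewer than $\eta N$ blocks that miss $C^-$.

Outside these two exceptional events, $|C^+\cap R|\le2\eta N^3K^3<3\eta n^3$. ∎

The next proof is modelled on density estimates for minimal surfaces. It uses a Peierls bound on boundaries of blocks, as in [KZ, P].

**Lemma 8.** There is $\eta_0>0$ such that $\bar\phi_L(z\in C^+,\ |C^+\cap R|<\eta_0n^3)\le Ce^{-cn}$.

*Proof.* Fix $K$ with $2^{55}\rho(K)^{1/250}\le e^{-2}$, and place the blocks so that $z\in B_0$. Let $N=\lfloor n/(8K)\rfloor$, and put
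$$Q_r=\bigcup_{\|a\|\le r}B_a,\qquad A_r=\{a:\|a\|\le r,\ B_a\cap C^+\ne\emptyset\},\qquad S_r=A_r\setminus A_{r-3}.$$
Then $Q_{2N}\subset R$. Throughout, suppose that $z\in C^+$ and $N\le r\le2N$.

*Step 1: a boundary of bad blocks.* Call two indices $*$-adjacent if their distance is $1$. Since $C^+$ is connected and infinite, every $*$-component of $A_r$ contains an index of norm $r$.

The *exterior boundary* of a finite $*$-connected set consists of the points outside it that are $*$-adjacent to it and are joined to infinity by a lattice path avoiding it. This boundary is connected [K, Lemma 2.23; T]. Let $\Gamma_r$ be the union of the exterior boundaries of the $*$-components of $A_r$. It is disjoint from $A_r$ and has the following properties.

(i) $|\Gamma_r|\ge\max(|A_r|^{2/3},N)$. Every axis-parallel line that meets $A_r$ also meets $\Gamma_r$. Some coordinate projection of $A_r$ has at least $|A_r|^{2/3}$ points, by the Loomis–Whitney inequality. Some projection has at least $r$ points, because $A_r$ joins $0$ to an index of norm $r$.

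(ii) Every $*$-component of $\Gamma_r\cup S_r$ meets $S_r$. Indeed, each exterior boundary is connected and contains a neighbour of an index of $A_r$ of norm $r$.

(iii) All but at most $26|S_r|$ indices $a\in\Gamma_r$ are bad and satisfy $\hat B_a\subset Q_r$. If $\|a\|\ge r-1$, then $a$ is $*$-adjacent to $S_r$. If $\|a\|\le r-2$, then $C^+$ misses $B_a$ but meets a $*$-adjacent block. So $\hat B_a$ contains a cluster of diameter at least $K$ that misses $B_a$.

*Step 2: the Peierls bound.* Fix a possible value $S$ of $S_r$, with $|S|=m\ge1$, and let $g\ge52m$. Exploring outwards from $S$ shows that at most $2^{27(g+m)}\le2^{54g}$ sets of size $g$ satisfy (ii). If $S_r=S$ and $|\Gamma_r|=g$, then by (iii) one of these sets contains at least $g/2$ bad indices $a$ with $\hat B_a\subset Q_r$. By (4), this event has $\Psi_{Q_r}$-value at most
$$2^{54g}\,2^g\,\rho(K)^{g/250}\le e^{-2g}.$$

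If $S_r=S$, every open edge of $\partial Q_r$ in $C^+$ touches a block indexed by $S$. At most $6K^2m$ edges of $\partial Q_r$ touch such blocks. Lemma 1 gives
$$\bar\phi_L(z\in C^+,\ S_r=S,\ |\Gamma_r|=g)\le(1-p)^{-6K^2m}e^{-2g}.$$

The set $S$ lies in a shell of at most $J=450N^2$ indices. The number of choices of $S$ is therefore at most $(eJ/m)^m\le\exp(4m^{3/4}J^{1/4})$. Also $m\le m^{3/4}J^{1/4}$. So there is a constant $C_1$ such that, whenever $g\ge C_1m^{3/4}N^{1/2}$, we have $g\ge 52m$ and
$$\bar\phi_L(z\in C^+,\ |S_r|=m,\ |\Gamma_r|=g)\le e^{-g}.$$
Sum over $r$, $m$ and $g\ge N$, and use (i). Outside an event of probability at most $CN^3e^{-N}$, the event $z\in C^+$ implies
$$|A_r|^{2/3}\le C_1|S_r|^{3/4}N^{1/2}\qquad\text{for all }N\le r\le2N.\tag{5}$$

*Step 3: growth.* By concavity of $t\mapsto t^{1/9}$ and by (5),
$$|A_r|^{1/9}-|A_{r-3}|^{1/9}\ \ge\ \tfrac19|S_r|\,|A_r|^{-8/9}\ \ge\ cN^{-2/3}.$$
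Sum over the at least $N/3$ values $r=2N,2N-3,\dots$ in $[N,2N]$. This gives $|A_{2N}|^{1/9}\ge cN^{1/3}$. Hence $|C^+\cap R|\ge|A_{2N}|\ge\eta_0n^3$ for a constant $\eta_0>0$. ∎

We can now prove the four parts of Theorem 2.

**(a)** The claim is trivial for $x\notin[-L,L]^2$. Otherwise, fix an edge of layer $0$ joining the cylinder to its exterior. By (3), it is open with probability at least $v/(v+\hat q)$. Given all such boundary edges, (3) and (H) show that the inner edges of the layer dominate the free $(p,\tilde q)$ measure on the square. By Lemma 5(a), $(x,0)$ is joined to the exterior within its layer with probability at least $\alpha v/(v+\hat q)$. Now apply the first inequality of Theorem 1(b).

**(b)** Combine Lemma 8 with Lemma 7 for $\eta=\eta_0/3$.

**(c)** We first show that $\bar\phi_L(z\in U)\le Ce^{-cn}$ for $z=(x,-n)$. Take $K=\lfloor n/10\rfloor$ and $z\in B_0$. If $z\in U$, then the cluster of $z$ is not $C^-$ and it leaves $\hat B_0$. So one of the following occurs.

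- $C^+$ meets $\hat B_0$. This is exponentially unlikely by (b) and a union bound.
- $C^-$ misses $B_0$. This is exponentially unlikely by Theorem 1(a) and Lemma 5(b) with $N=\eta=1$.
- The index $0$ is bad and $C^+$ misses $\hat B_0$. This is exponentially unlikely by Lemma 1 with $F=\emptyset$ and Lemma 6.

Now let $n\ge1$. If $D(x,\Sigma)\ge n$, then either $(x,k)\in C^-$ for some $k\ge n$, or $(x,-k)\in U$ for some $k\ge n-1$. Summing over $k$ proves (c).

**(d)** Suppose that $\Delta$ contains the plaquette centred at $(x,-n+\frac12)$. Since $\Delta$ is connected and infinite, it contains a self-avoiding chain of $\ell=\lfloor n/4\rfloor$ plaquettes starting there. These are dual to closed edges of $E(R)$.

Each plaquette has $12$ neighbours, so there are at most $12\cdot11^{\ell}$ such chains. By (b), and Lemma 1 with $F=\emptyset$, the event has probability at most
$$Cn^3e^{-cn}+12\big(11(1-\pi)\big)^{\ell}.$$
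The hypothesis $v>10q$ says exactly that $11(1-\pi)<1$. Sum over heights and use the reflection symmetry. ∎

## 6. Proof of Theorem 3

We use the following result of Jiang and Lang [JL, Proposition 1].

> Let $D\ge3$, and let $\varrho$ be a nonzero finite measure with compact support in $\mathbb R^N$. The spin system on $\mathbb Z^D$ with single-site measure $\varrho$ and weight $\exp(\beta\sum_{x\sim y}S_x\cdot S_y)$ has a translation-invariant Gibbs state satisfying $\operatorname{Var}(a\cdot S_0)\le C_D\|a\|_2^2/\beta$ for all $a\in\mathbb R^N$. The constant $C_D$ depends only on $D$.

It follows from the infrared bound [FSS], applied at external fields where the pressure is differentiable, on letting the field tend to zero. Jiang and Lang apply it to an antiperiodic Ising slab. We twist the slab by a cyclic shift of the colours, and replace their Ising-specific arguments by Lemma 2.

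**Construction.** Let $\xi_z\in\mathbb R^q$ be the basis vector indexed by the colour $\sigma_z$, so that $\xi_z\cdot\xi_{z'}=\mathbf 1\{\sigma_z=\sigma_{z'}\}$. Consider configurations satisfying
$$\sigma_{(x,j+n)}=\sigma_{(x,j)}+1\pmod q.$$
Apply the quoted result with $D=d-1$ to the columns $S_x=(\xi_{(x,1)},\dots,\xi_{(x,n)})$, with single-site weight $\exp(\beta\sum_{j=1}^n\xi_{(x,j)}\cdot\xi_{(x,j+1)})$. This gives a measure $\nu_n$ under which each coordinate of a sum of $k\le n$ vertically consecutive $\xi$'s has variance at most $Ck$.

For $m\in\mathbb R^q$, let $\operatorname{gap}(m)$ be the difference between its two largest coordinates. Put $m_j=\nu_n(\xi_{(0,j)})$. Since $m_{j+n}$ is a cyclic shift of $m_j$, no single colour is the strict maximiser for every $j$. So some $j$ satisfies
$$\operatorname{gap}(m_j)\le2\|m_{j+1}-m_j\|.$$
Translate this $j$ to $0$, and let $\nu$ be a weak limit point as $n\to\infty$. The interaction is invariant under shifts of the colours, so any $n$ consecutive layers form a fundamental domain. Each local DLR equation therefore holds for large $n$, and $\nu$ is a Potts Gibbs state.

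Suppose, for a contradiction, that $\nu$ is translation invariant. Then $m=\nu(\xi_0)$ has gap $0$. By the variance bound, the average of $\xi$ over $[1,k]^d$ converges to $m$ in $L^2$.

**There is exactly one infinite cluster.** Open each edge with equal spins independently with probability $p=1-e^{-\beta}$, and let $P$ be the law of the resulting edge configuration. Given the spins and the edges in a cube $Q$, all of $\partial Q$ is closed with probability at least $(1-p)^{|\partial Q|}$. Given only that $\partial Q$ is closed, the edges in $Q$ have the free random-cluster law. So Lemma 2 applies, and there is at most one infinite cluster.

Condition on all edges other than $e$. If the ends of $e$ are joined, then $e$ is open with probability $p$. If they are not joined and one of their clusters is finite, summing over the colour of that cluster gives probability $\pi$. The remaining case, of two distinct infinite clusters, has probability zero, because $e$ is closed with conditional probability at least $1-p$.

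By (H), $P$ dominates the free measure on every cube. Since $p>p_c(\mathbb Z^d,q)$, there is almost surely exactly one infinite cluster. By stationarity its density $\Theta$ is almost surely positive.

**Conclusion.** Given the edges and the colour $I$ of the infinite cluster, the finite clusters have independent uniform colours. For a cube $Q$, the conditional variance of each coordinate of the average of $\xi$ over $Q$ is at most
$$|Q|^{-2}\sum_{z\in Q}|C(z)\cap Q|\,\mathbf 1\{|C(z)|<\infty\},$$
where $C(z)$ is the cluster of $z$. The mean of this bound tends to $0$ as $Q$ grows.

So the averages converge in probability to the vector with coordinates $\Theta\mathbf 1\{i=I\}+(1-\Theta)/q$. Its gap is $\Theta>0$, which contradicts $\operatorname{gap}(m)=0$. Hence $\nu$ is not translation invariant. ∎
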